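\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\rhobar{\overline{\rho}}
\def\Tbar{\overline{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cy}{\chi_{\mathrm{cyc}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Hom}{\operatorname{Hom}}
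\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frob}{\operatorname{Frob}}

\title[Parity for non-geometric Galois representations]{On the parity of Selmer ranks for non-geometric Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the parity of the rank of Greenberg's Selmer group for symplectic self-dual $p$-adic Galois representations of number fields, under conditions on $p$ and on the reduction modulo $p$. The representations need not be de Rham or automorphic, and need not lie in a family with a classical point.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field with $r_2$ complex places, let $p$ be an odd prime and let $\cO$ be the ring of integers of a finite extension $E/\Q_p$. Let $T$ be a free $\cO$-module of rank $2n$ with a continuous, almost everywhere unramified action of $G_K$ and a perfect alternating equivariant pairing
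\[T\times T\rightarrow \cO(1).\]
Suppose that for each $v\mid p$ we are given a $G_{K_v}$-stable Lagrangian summand $T_v^+\subset T$. Put $V=T[1/p]$, $V_v^+=T_v^+[1/p]$ and $V_v^-=V/V_v^+$.

Greenberg's Selmer group $\Sel(V)\subset H^1(K,V)$ consists of the classes that are unramified away from $p$ and come from $H^1(K_v,V_v^+)$ at each $v\mid p$. The rank of its extended version \cite{NekSC} is
\[r(V):=\dim\Sel(V)+\sum_{v\mid p}\dim H^0(K_v,V_v^-).\]
At a finite place $v\nmid p$ the Weil--Deligne representation of $V$ has a root number $\varepsilon_v(V)=\pm1$. Viewing $\det V_v^+$ as a character of $K_v^*$, we define
\[w(V):=(-1)^{nr_2}\prod_{v\nmid p\infty}\varepsilon_v(V)\prod_{v\mid p}(\det V_v^+)(-1).\]
For the Tate module of an abelian variety with good ordinary reduction above $p$, these are the $p^\infty$-Selmer corank and the global root number, and the equality $(-1)^{r(V)}=w(V)$ is the $p$-parity conjecture. Both sides make sense, however, when $V$ has no connection with geometry and no complex $L$-function. We prove the equality in this setting.

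\textit{Hypothesis $(\star)$}, stated in Section \ref{sec:main}, asks that $p\geq 4n[K:\Q]+2$ be unramified in $K$, that $\Ind_K^\Q\Tbar$ be absolutely irreducible over $\Q(\zeta_p)$, and that the reductions $\Tbar{}_v^+$ be generic in a weak sense.

\begin{thmn}[Theorem \ref{main}]
If $T$ satisfies Hypothesis $(\star)$, then
\[(-1)^{r(V)}=w(V).\]
\end{thmn}

There are two reasons to leave the geometric setting. Firstly, Selmer groups are studied in $p$-adic families, and almost all members of a family are not de Rham. By Nekov\'a\v{r} \cite{Nek3} and Pottharst--Xiao \cite{PX}, parity propagates along self-dual families, but one needs a point to start from. If $K$ has a complex place, classical points can be scarce \cite{CM}, and there may be none. Secondly, the question is already of interest for characters. If $L/K$ is quadratic and $L$ has no CM subfield, no self-dual anticyclotomic family of characters of $G_L$ contains a de Rham point. Corollary \ref{characters} shows that a sign $-1$ nevertheless produces Selmer classes for every member of the family.

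Earlier absolute results concern geometric representations, mostly of small rank. We mention elliptic curves \cite{DD}, Hilbert modular forms \cite{NekSC,JN,BKNO} and the $2$-parity of abelian surfaces \cite{DM}. In general rank there are results comparing two congruent representations, due to Mazur--Rubin \cite{MR} and Nekov\'a\v{r} \cite{NekLC}; see also \cite{GJS} for Panchishkin representations.

\textbf{Strategy}: Show that $(-1)^{r(V)}w(V)$ is unchanged when we induce to $\Q$ and pass to a suitable crystalline lift of the residual representation. This lift is in general no longer induced from $K$, but it is potentially automorphic. Over a totally real field $F$, change the lift again until $H^1_f(F,V)$ and $H^1_f(F,V(-1))$ both vanish. It then remains to prove that the associated cuspidal representation $\pi$ has root number $+1$.

\textbf{The main point}: If the root number were $-1$, the non-tempered parameter $\pi\boxplus[2]$ would contribute to a definite group $\SO(2n+3)$. Deform this contribution $p$-adically. The vanishing of the two Selmer groups forces the neighbouring classical points to be endoscopic, with tempered parameters $\pi_i\boxplus\sigma_i$. The multiplicity formula for a tempered parameter contains no root number, and it says that these neighbours are not automorphic.

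Deforming a non-tempered point to construct Selmer classes is the method of Bella\"iche--Chenevier \cite{BC} and Skinner--Urban \cite{SU}. The multiplicity formula at an endoscopic point is compared with the one at nearby points in Ludwig's work on $\SL_2$ \cite{Lud}. Here such a comparison replaces the vanishing of $H^1_f(F,\Q_p(1))$, which fails for totally real $F\neq\Q$. Lowering Selmer ranks with auxiliary primes is familiar from \cite{BD,Zha}, and the use of a pair of primes goes back to \cite{KLR}.

\textbf{Outline of the paper.} Section \ref{sec:back} compares local conditions modulo $p$, and Section \ref{sec:lifts} collects the lifting theorems we use. In Section \ref{sec:lower} we lower Selmer ranks. Section \ref{sec:endo} contains the endoscopic argument. The theorem is proved in Section \ref{sec:main}.

\section{Background}\label{sec:back}

Let $\varpi$ be a uniformizer of $\cO$ and $k$ its residue field. We enlarge $E$ when necessary and fix $\Qbar_p\cong\C$. The cyclotomic character $\cy$ has Hodge--Tate weight $1$, corresponds to $|\cdot|$, and has reduction $\omega$. We write $h^i=\dim H^i$. A \textit{symplectic lattice} is a Galois module $T$ with a pairing as in the introduction.

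Let $F$ be a number field and $v$ a finite place. The Tate pairings on $H^1(F_v,V)$ and $H^1(F_v,\Tbar)$ are symmetric and non-degenerate. For Lagrangian subspaces $A,A'$ of the latter put
\[[A:A']:=\dim A/(A\cap A') \bmod 2.\]
This vanishes exactly when $A$ and $A'$ lie in the same one of the two components of the Lagrangian Grassmannian. If $\cL\subset H^1(F_v,V)$ is Lagrangian, let $\overline{\cL}$ be the image in $H^1(F_v,\Tbar)$ of its preimage in $H^1(F_v,T)$. It is again Lagrangian.

\begin{prop}\label{relative}
Let $T,T'$ be symplectic lattices over $F$ with the same symplectic reduction $\Tbar$, and assume $H^0(F,\Tbar)=0$. Let $(\cL_v)$ and $(\cL'_v)$ be Lagrangian local conditions for $V$ and $V'$, equal to the unramified ones for $v\nmid p$.
\begin{enumerate}
\item $\dim\Sel_\cL(V)-\dim\Sel_{\cL'}(V')\equiv\sum_v[\overline{\cL_v}:\overline{\cL'_v}] \pmod 2$.
\item For $v\nmid p$ we have $(-1)^{[\overline{\cL_v}:\overline{\cL'_v}]}=\varepsilon_v(V)\varepsilon_v(V')$.
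\end{enumerate}
\end{prop}
\begin{proof}
Flach's skew-symmetric pairing \cite{Fla} shows that $\Sel_\cL(V)$ and $\Sel_{\overline{\cL}}(\Tbar)$ have dimensions of the same parity. So (1) follows from \cite[Theorem 1.4]{MR}. Part (2) is the main local theorem of \cite{NekLC}.
\end{proof}

For $v\mid p$ and a stable Lagrangian $T^+\subset T$, let $H^1_+(V)$ be the image of $H^1(F_v,V^+)$ in $H^1(F_v,V)$, and define $H^1_+(\Tbar)$ likewise. Both are Lagrangian.

\begin{lem}\label{greenberg}
We have $[\overline{H^1_+(V)}:H^1_+(\Tbar)]\equiv h^0(F_v,\Tbar{}^-)-h^0(F_v,V^-)$.
\end{lem}
\begin{proof}
Let $B$ be the torsion submodule of $H^1(F_v,T^-)$. The right hand side is $\dim B/\varpi B$. The left hand side is the dimension of the image in $B/\varpi B$ of
\[B_0:=\ker\big(B\rightarrow H^2(F_v,T^+)\big).\]
The torsion of $H^2(F_v,T^+)$ is dual to $B$, so $B_0$ is the kernel of a pairing on $B$. It suffices to show that this pairing is skew-symmetric, for then $(B/B_0)\otimes k$ has even dimension.

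The class $e$ of the extension $T$ lies in $H^1(F_v,(\Sym^2T^+)(-1))$. For large $m$, elements of $B$ come from classes $a,b\in H^0(F_v,T^-/\varpi^m)$. Up to a fixed sign they pair to $e\cup\beta a\cup b$, where $\beta$ is the Bockstein map modulo $\varpi^m$. Now $\beta e=0$, and $\beta(e\cup a\cup b)=0$ because $H^2(F_v,\cO(1))$ is torsion free. The Leibniz rule gives the claim.
\end{proof}

Fix a large integer $h$. A finite $G_{F_v}$-module, $v\mid p$, is \textit{torsion crystalline} if it is a subquotient of a lattice in a crystalline representation with weights in $[-h,h]$. By Liu's theorem \cite{Liu}, a lattice all of whose finite quotients are torsion crystalline is crystalline. A cocycle with values in a finite module killed by $p^a$ is called crystalline if the associated extension of $\Z/p^a$ is torsion crystalline at the places above $p$.

\begin{lem}\label{module}
Let $\Gamma$ be $G_{F,S}$, or $G_{F_v}$ with $v\mid p$. Let $W$ be a representation of $\Gamma$ on a finite free module over a complete local noetherian $\cO$-algebra $R$ with residue field $k$. Assume that its finite quotients are torsion crystalline above $p$. Then there is a finitely generated $R$-module $\cX(W)$ such that, for $R$-modules $M$ of finite length, $\Hom_R(\cX(W),M)$ is the module of crystalline cocycles $\Gamma\rightarrow W\otimes_RM$. Its fibre at a closed point $y$ of $\Spec R[1/p]$ is dual to the space of cocycles with values in $W_y$ whose classes lie in $H^1_f$ above $p$.
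\end{lem}
\begin{proof}
The functor $M\mapsto Z^1(\Gamma,W\otimes M)$ is represented by a finitely generated module. Consider its open submodules modulo which the universal cocycle is crystalline. They are stable under enlargement and finite intersection, since torsion crystalline modules are stable under sums and subquotients. Divide by their intersection. The last assertion follows from Liu's theorem.
\end{proof}

By a \textit{component} at $v$ we mean the reduced $\cO$-flat ring $R_v$ of a geometrically irreducible component of the generic fibre of the space of $\GSp_{2n}$-valued lifts of $\Tbar|_{G_{F_v}}$ with multiplier $\cy$. For $v\mid p$ we take crystalline lifts of fixed Hodge--Tate weights \cite{Kis,BG}.

\begin{lem}\label{component}
Let $V,V'$ be points of one component $R_v$, with $H^0(F_v,V)=H^0(F_v,V')=0$. Then $[\overline{H^1_f(F_v,V)}:\overline{H^1_f(F_v,V')}]=0$.
\end{lem}
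\begin{proof}
Represent the cohomology of the universal lift over $R_v$ by a minimal complex $P^0\rightarrow P^1\rightarrow P^2$ of finite free modules. Tate duality is a quasi-isomorphism $P\rightarrow P^\vee[-2]$, symmetric up to homotopy. As $2$ is invertible we may make it symmetric, and by minimality it is an isomorphism. So $P^1$ carries a perfect symmetric form lifting the one on $P^1\otimes k=H^1(F_v,\Tbar)$. Its Lagrangian Grassmannian over $R_v$ has two components.

The locus $U\subset\Spec R_v[1/p]$ where $H^0$ vanishes is open and connected. Over $U$ the groups $H^1$ form a vector bundle, and the groups $H^1_f$ form a subbundle. Indeed both are zero if $v\nmid p$. If $v\mid p$, the module of Lemma \ref{module} has constant fibre rank on the reduced scheme $U$. The preimage of this subbundle in $\ker(P^1\rightarrow P^2)$ is Lagrangian in $P^1|_U$, so it stays in one component. At an $\cO$-point its reduction is $\overline{H^1_f}$.
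\end{proof}

\section{Geometric lifts}\label{sec:lifts}

In Sections \ref{sec:lifts}--\ref{sec:endo} the field $F$ is totally real, $p\geq4n+2$, and
\[\rhobar:G_F\rightarrow\GSp_{2n}(k)\]
has multiplier $\omega$ and is absolutely irreducible over $F(\zeta_p)$. Then $\rhobar(G_{F(\zeta_p)})$ is adequate \cite[Proposition 2.1.2]{BLGGT}. Lifts of $\rhobar$ have multiplier $\cy$ and are almost everywhere unramified. We put $\fg=\mathfrak{sp}_{2n}$, with the adjoint action.

\begin{defn}
A lift $V$ of $\rhobar$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] At each $v\mid p$ it is crystalline and potentially diagonalizable. Any two of its $2n$ Hodge--Tate weights at the same embedding differ by at least $2$. It has a Lagrangian subrepresentation $V_v^+$ all of whose weights are $\geq2$.
\item[(G2)] There are places $w_1,w_2\nmid p$ where inertia acts unipotently, with regular monodromy at $w_1$ and monodromy of rank one at $w_2$.
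\end{enumerate}
\end{defn}

A good lift has Zariski dense image in $\GSp_{2n}$. Indeed, the identity component of the closure is reductive and contains a regular unipotent element, so it acts irreducibly. It also contains a transvection, hence all of $\Sp_{2n}$.

\begin{lem}\label{G1}
If one point of a component $R_v$, $v\mid p$, satisfies (G1), then all do.
\end{lem}
\begin{proof}
Only the existence of $V_v^+$ needs proof. By weak admissibility it means that the Newton and Hodge polygons meet at abscissa $n$, where the latter has a vertex. The $n$-th coefficient of the characteristic polynomial of the linearized crystalline Frobenius lies in $R_v[1/p]$ \cite{Kis}. Normalized by the Hodge polygon, it has absolute value at most $1$ everywhere, with equality exactly where the polygons meet. It therefore lies in the normalization of $R_v$. This ring is local, so the coefficient is a unit everywhere or nowhere.
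\end{proof}

A lift is \textit{automorphic} if its Weil--Deligne representations are, up to Frobenius semisimplification, the parameters of $\pi\otimes|\cdot|^{1/2}$ for a regular algebraic self-dual cuspidal representation $\pi$ of $\GL_{2n}/F$. Such a $\pi$ is of symplectic type, as its archimedean parameters are not orthogonal. If (G1) holds, then $w(V)=\varepsilon(\frac12,\pi)$: both $\prod_{v\mid p}(\det V_v^+)(-1)$ and the archimedean root number are $-1$ raised to the sum of the positive weights.

Let $S$ be a finite set of finite places containing those above $p$ and those where $\rhobar$ ramifies. Choose components $R_v$ for $v\in S$, satisfying (G1) for $v\mid p$. Let $R$ be the deformation ring of $\rhobar$ as a representation of $G_{F,S}$ with these local conditions.

\begin{thm}[\cite{BLGGT,BG,All}]\label{lifting}\
\begin{enumerate}
\item We have $R=B/(f_1,\dots,f_r)$, where $B$ is a power series ring over $\widehat{\bigotimes}_{v\in S}R_v$ and $\dim B-r\geq1$. Such a presentation also exists if unions of components are allowed at places $v\nmid p$.
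\item The ring $R$ is finite over $\cO$. In particular it has a $\Qbar_p$-point.
\item A lift satisfying (G1) becomes automorphic over a totally real Galois extension of $F$ linearly disjoint from $F(\rhobar,\zeta_p)$. It is pure of weight $-1$ at every finite place, and $H^1_f(F,\fg)=0$.
\item If one lift satisfying (G1) is automorphic, then all are.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is the presentation of \cite[Section 4]{BG}; note that $\rhobar$ is odd. Part (2) is the argument of Khare--Wintenberger. Over a suitable quadratic CM extension in which $S$ splits, \cite[Theorem 4.3.1]{BLGGT} gives a polarized lift on the corresponding components for $\GL_{2n}$. This lift is potentially automorphic by Theorem 4.5.1 there. The polarized deformation ring over the larger field is then finite by Theorem 2.3.2, and $R$ is finite over it as in Lemma 1.2.3. In (3), potential automorphy is \cite[Theorem 4.5.1 and Corollary 4.5.2]{BLGGT}, purity and local-global compatibility are in \cite{Car}, and the vanishing is \cite[Theorem B]{All}. Part (4) is \cite[Theorem 4.2.1]{BLGGT} with quadratic base change.
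\end{proof}

Purity gives $H^1(F_v,V)=0$ for $v\nmid p$. It also gives $H^1=H^1_f$ at $v\nmid p$, and $H^1_g=H^1_f$ at $v\mid p$, for each of $V$, $V(-1)$ and $\fg$.

\begin{rem}\label{monodromy}
Let $v\nmid p$. Call a local lift generic if $\Hom_{G_{F_v}}(V,V(1))=0$; pure lifts are generic. Generic points of one component have isomorphic restrictions to inertia \cite[Lemmas 1.3.2 and 1.3.4]{BLGGT}. If $v$ splits completely in $F(\rhobar,\zeta_p)$, there is a generic lift with regular unipotent monodromy. There is also one with monodromy of rank one, the sum of a non-split extension of $1$ by $\cy$ and a generic unramified representation. So we can impose (G2) in Theorem \ref{lifting}. On a component of the second kind every pure point has root number $-1$, because its special summand is twisted by a quadratic character with trivial reduction.
\end{rem}

\section{Lowering Selmer ranks}\label{sec:lower}

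For a good lift put $b(V):=h^1_f(F,V)+h^1_f(F,V(-1))$.

\begin{prop}\label{lower}
Let $V$ be a good lift with $h^1_f(F,V)$ even and $b(V)>0$. Then there is a good lift $V'$ with $w(V')=w(V)$, with $h^1_f(F,V')$ even, and with $b(V')<b(V)$.
\end{prop}

The proof occupies this section. Let $\rho$ be the action on $V$. Choose $S$ containing the ramification of $V$ and components $R_v$ through $V$, and write $\Gamma=G_{F,S}$.

The Greenberg--Wiles formula and (G1) give $h^1_f(F,V(-1))=h^1_f(F,V(1))$. So for some $i\in\{0,1\}$, with $W=V(-i)$ and $W'=V(i)=W^*(1)$, there are cocycles $x,y$ representing non-zero classes in $H^1_f(F,W)$ and $H^1_f(F,W')$. If $i=0$ we take them linearly independent.

The pair $(\rho,x)$ is a homomorphism $\Gamma\rightarrow\GSp_{2n}\ltimes W$. It makes the Lie algebra $M$ of $\Sp_{2n}\ltimes W$ a $\Gamma$-module, with exact sequences
\[0\rightarrow W\rightarrow M\rightarrow\fg\rightarrow0,\qquad 0\rightarrow\fg^*(1)\rightarrow M^*(1)\rightarrow W'\rightarrow0.\]

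\begin{lem}\label{commutator}
The cocycle $y$ lifts to a cocycle $\tilde y:\Gamma\rightarrow M^*(1)$. For every non-zero $H\in\fg$ there is a commutator $\gamma$ of two elements of $\ker\rho$ with $\tilde y(\gamma)\in\fg^*(1)$ and $\langle H,\tilde y(\gamma)\rangle\neq0$.
\end{lem}
\begin{proof}
The obstruction lies in $H^2(\Gamma,\fg^*(1))$. Its localization at $v\in S$ pairs with $Y\in H^0(F_v,\fg)$ to $\pm\langle Yx,y\rangle_v$, which is zero as both classes lie in $H^1_f$. The locally trivial part of $H^2(\Gamma,\fg^*(1))$ is dual to a subspace of $H^1_f(F,\fg)=0$. So $\tilde y$ exists.

The Lie algebra of $\rho(\Gamma)$ is reductive and acts absolutely irreducibly, with non-zero multiplier. Hence $\rho(\Gamma)$ contains a scalar of infinite order, and restriction to $\ker\rho$ is injective on $H^1(\Gamma,W)$ and $H^1(\Gamma,W')$. By Schur's lemma the vectors $(x(a),y(a))$, $a\in\ker\rho$, therefore span $W\oplus W'$. For $a,b\in\ker\rho$ the cocycle relation gives $\tilde y([a,b])=(a-1)\tilde y(b)-(b-1)\tilde y(a)$, so
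\[\langle H,\tilde y([a,b])\rangle=\pm\big(\langle Hx(a),y(b)\rangle-\langle Hx(b),y(a)\rangle\big).\]
This is the restriction of a non-zero bilinear form on $W\oplus W'$.
\end{proof}

By adequacy the semisimple elements of $\rhobar(G_{F(\zeta_p)})$ span the matrix algebra. Symplectic involutions are self-adjoint and so do not span it. Thus some semisimple element has an eigenvalue $\alpha\neq\pm1$. Having order prime to $p$, it is the image of some $\sigma\in\Gamma$ with $\cy(\sigma)=1$. By Zariski density we may assume
\[\det(\rho(\sigma)-1)\neq0.\]
Decompose $T$ according to the residual eigenvalues of $\rho(\sigma)$. Let $H\in\fg$ act by $1$ on the $\alpha$-part, by $-1$ on the $\alpha^{-1}$-part and by $0$ on the rest. Take $\gamma$ as in Lemma \ref{commutator} and put $\sigma_1=\sigma$, $\sigma_2=\sigma\gamma$. These two elements act in the same way on $M$.

For each $N\geq1$ choose distinct places $q_1,q_2\notin S$ of norm $1$ modulo $p^N$, with $\rhobar(\Frob_{q_j})=\rhobar(\sigma)$, such that $\Frob_{q_j}\rightarrow\sigma_j$ in $\Gamma$ as $N\rightarrow\infty$. Fix a basis of $\Z_p(1)$, and let $\tau_j$ be an element of inertia at $q_j$ which maps to it under the tame character.

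Let $R_N$ be the deformation ring with the conditions $R_v$ at $S$ and the following Taylor--Wiles condition at $q_j$: inertia acts by a character on the $\alpha$-part of Frobenius, by its inverse on the $\alpha^{-1}$-part, and trivially on the rest. Write $1+u_j$ for the value of this character on $\tau_j$. The local lifting ring is formally smooth over $\cO[[u_j]]/((1+u_j)^{p^{N_j}}-1)$ for some $N_j\geq N$.

Every $\Qbar_p$-point $V'$ of $R_N$ is good, by Lemma \ref{G1} and Remark \ref{monodromy}. It has $\varepsilon_{q_j}(V')=1$, since the inertial character has odd order. By Proposition \ref{relative} and Lemma \ref{component}, $w(V')=w(V)$ and $h^1_f(F,V')$ is even. So it suffices to derive a contradiction from the assumption
\begin{equation}\label{assume}
b(V')\geq b(V)\quad\text{for all $N$ and all $\Qbar_p$-points $V'$ of $R_N$.}
\end{equation}
Let $\xi:R_N\rightarrow\cO$ be the point given by $V$.

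\begin{lem}\label{tangent}
There are $c,e\geq1$, independent of $N$, with the following property. Put $m=\lfloor N/e\rfloor$. There is a homomorphism $\theta_N:R_N\rightarrow(\cO/p^m)[t]/(t^2)$ lifting $\xi$ modulo $p^m$, with
\[\theta_N(u_1)=p^{2c}t,\qquad\theta_N(u_2)=-p^{2c}t,\]
which kills every element of $R_N$ that vanishes at all $\Qbar_p$-points.
\end{lem}
\begin{proof}
Put $\Lambda=\cO[[u_1,u_2]]$. In the presentation of $R_N$ from Theorem \ref{lifting}(1), omit the two relations $(1+u_j)^{p^{N_j}}=1$ and lift the $f_i$. We obtain a $\Lambda$-algebra $\tilde R_N$ all of whose irreducible components have dimension at least $3$, with $\tilde R_N/(u_1,u_2)=R$. It is generated as a $\Lambda$-module by $e:=\dim_kR/\varpi$ elements. Let $R'$ be its quotient by a minimal prime contained in $\ker\xi$. Then $\Lambda\subset R'$.

The cotangent module of $R$ at $\xi$ is finite because $H^1_f(F,\fg)=0$. Let $p^c$ kill it. The ideal $I=\ker(\xi:R'\rightarrow\cO)$ then satisfies
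\begin{equation}\label{cotangent}
p^cI\subset\cO u_1+\cO u_2+I^2.
\end{equation}
So the completion of $R'[1/p]$ at $\xi$, which has dimension $2$, is $E[[u_1,u_2]]$. Set $u_1=t$ and $u_2=-t$. Induction with \eqref{cotangent} shows that the coefficient of $t^l$ in any element of $I$ lies in $p^{-c(2l-1)}\cO$. Replacing $t$ by $p^{2c}t$ gives a homomorphism $\theta:R'\rightarrow\cO[[t]]$. It maps the ideal
\[J=\big((1+u_1)^{p^N}-1,\ (1+u_2)^{p^N}-1\big)\subset\Lambda\]
into $p^N\cO[[t]]$. It therefore induces a map $\theta_N$ on $R_N$.

Let $\phi\in R'$ be the image of a lift of an element vanishing at all points of $R_N$. Its minimal polynomial lies in $\Lambda[X]$ and has degree at most $e$. The map $\Spec R'\rightarrow\Spec\Lambda[\phi]$ is surjective, so this polynomial becomes a power of $X$ at every $\Qbar_p$-point of $\Lambda/J$. As $\Lambda/J$ is reduced and $\cO$-flat, its lower coefficients lie in $J$. Hence $\theta(\phi)^e\in p^N\cO[[t]]$ and $\theta(\phi)\in p^m\cO[[t]]$.
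\end{proof}

\begin{lem}\label{deform}
Assume \eqref{assume}. After $x$ is multiplied by a power of $p$ independent of $N$, its reduction modulo $p^m$ lifts to a crystalline cocycle for the deformation $\theta_N$.
\end{lem}
\begin{proof}
Apply Lemma \ref{module} to $\mathbf T\oplus\mathbf T(-1)$, where $\mathbf T$ is the universal deformation over $R_N$. The resulting module $\cX_N$ has fibre rank $4n+b(V')$ at a point $V'$. Put $s=4n+b(V)$, and choose a presentation with $g$ generators and relation matrix $P$. By \eqref{assume} the minors of $P$ of size $g-s+1$ vanish at all points. So $\theta_N$ kills them.

The torsion of $\cX_N\otimes_\xi\cO$ has bounded order. Indeed, the dual of this module consists of cocycles with values in $(T\oplus T(-1))\otimes E/\cO$. Those unramified at $q_1,q_2$ form a group independent of $N$. The value at $\tau_j$ is killed by $\Frob_{q_j}-\mathrm Nq_j$, whose determinant has a non-zero limit.

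Hence there is $a$, independent of $N$, such that some minor $\Delta$ of size $g-s$ has $\xi(\Delta)\mid p^a$. We may assume that $x$ is integral, so that it is a vector in the kernel of $\xi(P)$. As the larger minors of $\theta_N(P)$ vanish, Cramer's rule lifts $\xi(\Delta)x$ to the kernel of $\theta_N(P)$. So $p^ax$ lifts.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Assume \eqref{assume} and rescale $x$ as in Lemma \ref{deform}; this does not affect the choice of $\gamma$. The deformation $\theta_N$ and the lift of $x$ form a first order deformation of $(\rho,x)$ modulo $p^m$. This is a cocycle $a_N$ with values in $M_\cO/p^m$, where $M_\cO\subset M$ is the natural lattice.

The local Galois groups are topologically finitely generated. Along a subsequence, the restrictions of $a_N$ at $v\in S$ therefore converge to cocycles $a_v:G_{F_v}\rightarrow M$, and $a_N(\tau_j)$ converges to some $U_j\in M^{\sigma}$. The images of $U_1,U_2$ in $\fg$ are $p^{2c}H$ and $-p^{2c}H$. Since $W^\sigma=0$, we have $U_2=-U_1$.

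Let $z:\Gamma\rightarrow M^*(1)$ be any cocycle, scaled to be integral. The invariant of $a_N\cup z$ at $q_j$ is $\langle a_N(\tau_j),z(\Frob_{q_j})\rangle$, up to a universal sign. In the limit the reciprocity law gives
\begin{equation}\label{reciprocity}
\sum_{v\in S}\langle a_v,z\rangle_v=\pm\langle U_1,z(\sigma\gamma)-z(\sigma)\rangle=\pm\langle U_1,z(\gamma)\rangle.
\end{equation}

Let $h_v\in H^1(F_v,\fg)$ be the image of $a_v$. For $v\mid p$, Liu's theorem shows that the deformations of $\rho$ and of the extension $x$ given by $a_v$ are crystalline. Thus $h_v\in H^1_f(F_v,\fg)$ for all $v\in S$.

First take $z$ with values in $\fg^*(1)$. It is a homomorphism on $\ker\rho$, so $z(\gamma)=0$. By \eqref{reciprocity} and Poitou--Tate duality, $(h_v)_{v\in S}$ comes from a global class. This class lies in $H^1_f(F,\fg)=0$. So every $h_v$ vanishes, and after conjugation $a_v$ deforms only $x$. It therefore comes from a class $x'_v\in H^1_f(F_v,W)$.

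Now take $z=\tilde y$. The left hand side of \eqref{reciprocity} is $\sum_v\langle x'_v,y\rangle_v=0$. The right hand side is $\pm p^{2c}\langle H,\tilde y(\gamma)\rangle\neq0$. This is a contradiction.
\end{proof}

\section{An endoscopic family}\label{sec:endo}

\begin{prop}\label{sign}
Let $V$ be a good automorphic lift with $b(V)=0$. Then $w(V)=1$.
\end{prop}

We use the following results on odd special orthogonal groups, split or not, and on metaplectic groups. They rest on Arthur's classification \cite{Art}, whose last ingredients are supplied by the preprints \cite{AGIKMS,HD}.

\begin{enumerate}
\item[(E1)] Tempered representations of $\SO(2m+1)$ over a local field are parametrized by pairs $(\phi,\eta)$. Here $\phi$ is a tempered symplectic parameter and $\eta$ is a character of the component group of its centralizer, with $\eta(-1)$ equal to the Kottwitz sign of the group \cite{Art,Ish}. For the compact real group, $\phi$ is a sum of two-dimensional representations. The values of $\eta$ on these alternate, starting with $-1$ on the summand of smallest weight.

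\item[(E2)] Suppose that a character $\chi$ of $\GL_1$ occurs in the normalized Jacquet module of a tempered representation along $\GL_1\times\SO(2m-1)$. Then $\chi$ occurs in the kernel of the monodromy operator of its parameter. For discrete series see \cite[Lemma 3.6]{MT} and \cite{Moe}; the tempered case follows by the geometric lemma.

\item[(E3)] An automorphic representation of a definite $\SO(2m+1)$ has an Arthur parameter $\Psi$ matching its Satake parameters and infinitesimal characters \cite{Shi,Ish}. If $\Psi$ is a sum of distinct cuspidal representations of symplectic type, then the local components lie in the $L$-packets of $\Psi$, and $\prod_v\eta_v(s)=1$ for all $s$ in the global component group \cite{Ish}.

\item[(E4)] The theta correspondence with quadratic spaces of dimension $2n+1$ and trivial discriminant transports (E1) to $\Mp_{2n}$. Let $\pi$ be a cuspidal representation of $\GL_{2n}$ of symplectic type, with tempered local parameters $\phi_v$. The representation with local data $(\phi_v,\eta_v)$ occurs in the discrete spectrum if and only if $\prod_v\eta_v(-1)=\varepsilon(\frac12,\pi)$ \cite{GI,Ish}.
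\end{enumerate}

For the rest of the section let $V$ be as in Proposition \ref{sign}, let $\pi$ be the associated representation, and suppose that $\varepsilon(\frac12,\pi)=-1$. Let $S$ consist of the places above $p$ and the ramified places of $V$. At each real place write $\pm a_1,\dots,\pm a_n$ for the infinitesimal character of $\pi$, so that $a_1>\dots>a_n\geq\frac32$.

Let $S_0$ be empty if $[F:\Q]$ is odd. Otherwise let it consist of one place outside $S$ of odd residue characteristic. Choose a totally definite quadratic space $Q$ over $F$ of dimension $2n+3$ and trivial discriminant, which is non-split at $S_0$ and split at all other finite places except possibly $w_1$. The freedom at $w_1$ ensures that $Q$ exists. Put $G=\SO(Q)$, and let $e_v$ be its Kottwitz signs, so that $\prod_ve_v=1$.

\begin{lem}\label{arthur}
There is an automorphic representation $\Pi$ of $G$ with infinitesimal character $(a_1,\dots,a_n,\frac12)$ at each real place, such that for finite $v\notin S_0$ the component $\Pi_v$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\tau_v$, with $\tau_v$ in the $L$-packet of $\pi_v$.
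\end{lem}
\begin{proof}
Fix an additive character. At finite places $v\neq w_1$ take $\eta_v=1$. At $w_1$ the parameter is irreducible, and we take $\eta_{w_1}(-1)=e_{w_1}$.

At a real place, as $a_n\geq\frac32$, the holomorphic or antiholomorphic discrete series with parameter $(a_1,\dots,a_n)$ occurs in the Weil representation attached to $Q_v$ \cite{KV}. In dimension $2n+1$ and trivial discriminant it corresponds to a representation of $\SO(2n,1)$ \cite{AB}. The Kottwitz sign of this group is $(-1)^{n(n-1)/2}$, while $e_v=(-1)^{(n+1)(n+2)/2}$. So this choice has $\eta_v(-1)=-e_v$. Altogether
\[\prod_v\eta_v(-1)=(-1)^{[F:\Q]+\#S_0}\prod_ve_v=-1.\]
By (E4) we obtain a discrete automorphic representation of $\Mp_{2n}$. It is cuspidal, being tempered at infinity.

Its local theta lifts to $Q_v$ are non-zero. For finite $v\notin S_0$ the space $Q_v$ is the next one in the Witt tower of $\tau_v$, and the lift is the stated Langlands quotient \cite[Theorem 4.3]{AG}. For $v\in S_0$ the parameter is unramified and tempered, so the first occurrence in the non-split tower is in dimension $2n+3$ \cite[Theorem 4.1]{AG}.

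The Rallis inner product formula \cite{GQT} expresses the norm of the global lift in terms of $L(\frac32,\pi)\neq0$ and local zeta integrals. These are non-zero at finite places because the local lifts are \cite[Section 11]{GQT}, and at real places by Schur orthogonality. So the global lift is non-zero. Let $\Pi$ be its restriction to $G$.
\end{proof}

For $v\in S$ the representation $\Pi_v$ embeds in $|\cdot|^{-1/2}\rtimes\tau_v$. If $v\nmid p$, choose a small level at $v$ with an Iwahori decomposition along $\GL_1\times\SO(2n+1)$, and let $U_v$ be the Hecke operator of a uniformizer $\varpi_v\in\GL_1$. Up to a fixed constant, its non-zero eigenvalues are values $\chi(\varpi_v)$ of characters in the Jacquet module. We select the eigenvalue on $\Pi_v$ given by $|\cdot|^{-1/2}$.

If $v\mid p$, take the parahoric level with Levi subgroup $\GL_n\times\GL_1$. Let $U_{v,n}$ and $U_{v,n+1}$ be the operators of the cocharacters $(1,\dots,1,0)$ and $(1,\dots,1,1)$, normalized by the weight as usual. The unramified representation $\Pi_v$ is a summand of the representation unitarily induced from $\GL_n\times\SO(3)$, with the trivial representation on $\SO(3)$ and either Lagrangian half of the Satake parameter of $\pi_v$ on $\GL_n$. So the decomposition given by $V_v^\pm$ provides an eigenvector on which $U_{v,n}$ is a unit and $U_{v,n+1}$ is non-zero.

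\begin{lem}\label{family}
There are integers $m_i\rightarrow\infty$, tending to $0$ in $\widehat\Z$, and automorphic representations $\Pi_i$ of $G$ of the same level as $\Pi$, with infinitesimal characters
\[(a_1+2m_i,\dots,a_n+2m_i,\tfrac12+m_i),\]
such that the following holds. They have systems of eigenvalues, in a fixed finite extension of $\Q_p$, for the spherical Hecke operators and the above $U$-operators, which converge to the chosen system of $\Pi$. The convergence is uniform on the integral spherical Hecke algebra.
\end{lem}
\begin{proof}
Use the overconvergent forms of \cite[Section 3]{Loe} for $\mathrm{Res}_{F/\Q}G$ and the above parabolic, along the line of weights in the direction $(2,\dots,2,1)$. Over a small disc around the weight of $\Pi$, the part of bounded slope is a finite projective module. The Hecke algebra acting on it is finite and torsion free over the disc, and the integral spherical operators are power-bounded. So the point of $\Pi$ is a limit of points of bounded degree above the integers $m_i$. For large $i$ these have small slope and are classical.
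\end{proof}

From now on we pass to subsequences freely. Let $\Psi_i$ be the parameter of $\Pi_i$. No two eigenvalues of its infinitesimal character differ by $1$, so $\Psi_i$ is a sum of regular algebraic cuspidal representations of symplectic type. These are tempered, and their Galois representations satisfy local-global compatibility \cite{Car} and are symplectic \cite{BCsign}. Let $\rho_i$ be the sum of these Galois representations, with multiplier $\cy$. We may assume that all $\rho_i$ are defined over $E$. Their traces converge uniformly to that of
\[V\oplus1\oplus\cy.\]
For $v\mid p$ the representation $\rho_i|_{G_{F_v}}$ is semistable. Since $U_{v,n}$ is a unit, its Newton and Hodge polygons meet at abscissa $n$. So it has an $n$-dimensional subrepresentation $\rho^+_{i,v}$, whose weights are those of $V_v^+$ increased by $2m_i$.

\begin{lem}\label{reducible}
The representation $\rho_i$ has a subrepresentation $V_i$ such that $V_i\rightarrow V$ and $\rho_{i,v}^+\rightarrow V_v^+$ in suitable bases.
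\end{lem}
\begin{proof}
This is a form of Ribet's lemma. Choose an element of $E[G_F]$ that acts on $V$ as an idempotent of rank one and acts as zero on $1$ and $\cy$. On $\rho_i$ it has a simple eigenvalue tending to $1$. Let $W_i$ be the subrepresentation generated by an eigenvector, with the lattice generated by that vector. By compactness these lattices and vectors converge, in suitable bases, to a representation $W_\infty$ with a cyclic vector fixed by the chosen element. The constituents of $W_\infty$ are among $V,1,\cy$, and its only irreducible quotient is $V$.

A limit of the $\rho_{i,v}^+$ has the weights of $V_v^+$, so it has no constituent $1$ or $\cy$. Hence $\rho_{i,v}^+\subset W_i$ for large $i$. The limit of these subspaces in $W_\infty$ maps isomorphically onto $V_v^+$.

Suppose that $W_\infty\neq V$. Then $W_\infty$ has a quotient that is a non-split extension of $V$ by a character $\chi\in\{1,\cy\}$. This gives a non-zero class in $H^1(F,V(-1)\otimes\chi)$. At $v\mid p$ the extension splits over $V_v^+$, so the class comes from $V_v^+(-1)\otimes\chi$. The weights of this representation are positive, so the class lies in $H^1_g$. By purity it lies in $H^1_f$ at every place. This contradicts $b(V)=0$.
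\end{proof}

\begin{lem}\label{endoscopic}
For large $i$ we have $\Psi_i=\pi_i\boxplus\sigma_i$, where $\pi_i$ corresponds to $V_i$ and $\sigma_i$ is cuspidal on $\GL_2$.
\end{lem}
\begin{proof}
As $V_i$ is the only constituent of $\rho_i$ with reduction $\rhobar$, it is symplectic. The representations $\rho_{i,v}^+(-2m_i)$ are semistable of fixed weights and converge to $V_v^+$. By purity $V_v^+$ is a smooth point of the semistable lifting ring \cite[Theorem D]{All}. It thus lies on a single component, which is crystalline, and for large $i$ these representations lie on it too. After a finite extension of $F_v$ the reductions become trivial, and $V_v^+\oplus V_v^-$ is potentially diagonalizable. To pass from this sum to its summands we need the following strengthening of (G1), which holds for all lifts used in Section \ref{sec:main}; see Remark \ref{strong} below:
\begin{equation}\label{pd}
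V_v^+\text{ is potentially diagonalizable for all }v\mid p.
\end{equation}
Given \eqref{pd}, $V_i|_{G_{F_v}}$ is an extension of two crystalline, potentially diagonalizable representations. It is crystalline because of the gap between their weights, and it is potentially diagonalizable by \cite[Section 1.4]{BLGGT}. So $V_i$ satisfies (G1), and it is automorphic by Theorem \ref{lifting}(4).

The constituents of $\Psi_i$ have even degree. It therefore suffices to show that $\Psi_i$ is not cuspidal. Suppose it is. Both $\rho_i$ and $V_i$ lie in compatible systems $(\rho_\lambda)$ and $(V_\lambda)$, and $\rho_\lambda$ is irreducible for some $\lambda$ \cite[Theorem 1.7]{PT}. Let $H_\lambda$ be the Zariski closure of the image of $\rho_\lambda\oplus V_\lambda$. The Zariski closure of the set of pairs of characteristic polynomials of elements of $H_\lambda$ is independent of $\lambda$. So the rank of $H_\lambda$ is independent of $\lambda$, and the weights of a maximal torus on $V_\lambda$ are among those on $\rho_\lambda$.

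This rank is $n+2$. Indeed $V_i$ has Zariski dense image in $\GSp_{2n}$, because irreducibility on $\fg$ is an open condition and the projective image is infinite. Modulo scalars, write $\pm e_1,\dots,\pm e_n,\pm\mu$ for the weights on $\rho_i$. If the rank were $n+1$, then $\mu$ would lie in the span of the $e_j$, with $\{\pm\mu\}$ the weights of a representation of $\mathfrak{sp}_{2n}$. So $\mu=0$, or $n=1$ and $\mu=\pm e_1$. Both contradict the regularity of the Hodge--Tate weights.

A maximal torus of $H_\lambda$ thus acts on $\rho_\lambda$ as a maximal torus of $\GSp_{2n+2}$, and its weights are distinct and extremal. If $\rho_\lambda$ is irreducible, the normalizer of the torus permutes them transitively. But it preserves the proper subset formed by the weights of $V_\lambda$.
\end{proof}

\begin{rem}\label{strong}
We include \eqref{pd} in condition (G1), in Proposition \ref{sign} and from now on. Sections \ref{sec:lifts} and \ref{sec:lower} are unaffected, because \eqref{pd} is also constant on a component $R_v$. To see this, let $A$ be the image of $R_v[G_{F_v}]$ in the matrix algebra over $R_v$, and let $\mathcal F$ be the projective $R_v$-scheme of $A$-stable Lagrangians. Hodge--Tate weights of subrepresentations are locally constant on $\mathcal F[1/p]$. So the subspaces $V_v^+$ form an open and closed subset which maps bijectively to $\Spec R_v[1/p]$ and is therefore irreducible. Its closure $\mathcal F^+$ is proper and birational over $R_v$. Hence its ring of functions is a local domain, and the traces of the $V_v^+$ form a pseudorepresentation over it. After a finite extension of $F_v$ the residual representation $\Tbar$ is trivial. The tautological bundle on the frame bundle of $\mathcal F^+$ then defines a map from a connected rigid space to the generic fibre of the crystalline lifting ring of the trivial representation of rank $n$. That generic fibre is smooth \cite{Kis}, so all the $V_v^+$ lie on one of its irreducible components.
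\end{rem}

\begin{proof}[Proof of Proposition \ref{sign}]
Let $s$ be the element of the component group of $\Psi_i$ that acts by $1$ on $\pi_i$ and by $-1$ on $\sigma_i$. Let $\eta_v$ be the character attached to $\Pi_{i,v}$. We compute $\eta_v(s)$ for large $i$. Note that $\eta_v(s)=1$ whenever the parameter of $\sigma_{i,v}$ is a sum of two characters, since $s$ then lies in a torus of the centralizer. This covers all finite $v\notin S\cup S_0$.

Let $v\mid p$. Normalize the slopes of Frobenius so that they compare with Hodge--Tate weights. Those on $V_i$ are $\pm2m_i+O(1)$. As $U_{v,n+1}/U_{v,n}$ has bounded valuation, $\rho_i$ also has the slopes $\pm m_i+O(1)$. These belong to $\sigma_i$. So the Iwahori-spherical representation $\sigma_{i,v}$ is not special, and $\eta_v(s)=1$.

Let $v\in S$, $v\nmid p$. The eigenvalue of $U_v$ gives a character $\chi_i$ in the Jacquet module of $\Pi_{i,v}$ with
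\[\beta_i:=\chi_i(\varpi_v)|\varpi_v|^{1/2}\rightarrow1.\]
By (E2), $\chi_i$ occurs in the kernel of monodromy of the parameter of $\pi_{i,v}$ or of $\sigma_{i,v}$. If the first case occurred infinitely often, then Frobenius would have the eigenvalue $1$ on the kernel of monodromy of $V$. This contradicts purity. So we are in the second case, and $\sigma_{i,v}$ is not supercuspidal. It is not special either, since that would give $\beta_i=\pm|\varpi_v|$. Hence $\eta_v(s)=1$.

Let $v\in S_0$. Here $V$ is unramified, and no two of its Frobenius eigenvalues have ratio $|\varpi_v|$. As $V_i\rightarrow V$, the representation $V_i$ is unramified at $v$ for large $i$. So $\eta_v(-s)=1$, and $\eta_v(s)=\eta_v(-1)=e_v=-1$.

At a real place $\sigma_i$ carries the smallest weight $\frac12+m_i$, and $\eta_v(s)=-1$ by (E1). Therefore
\[\prod_v\eta_v(s)=(-1)^{[F:\Q]+\#S_0}=-1.\]
This contradicts (E3).
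\end{proof}

\section{The parity theorem}\label{sec:main}

We first combine the last two sections. Recall that (G1) now includes \eqref{pd}.

\begin{prop}\label{good}
For $F$ and $\rhobar$ as in Section \ref{sec:lifts}, every good lift $V$ satisfies $(-1)^{h^1_f(F,V)}=w(V)$.
\end{prop}
\begin{proof}
Let $L/F$ be as in Theorem \ref{lifting}(3). By Solomon's induction theorem the trivial character of $\Gal(L/F)$ is an integral combination of characters $\Ind_{F'}^F1$ with $L/F'$ solvable. Both sides of the formula over $F'$ depend multiplicatively on $\Ind_{F'}^F1$, by Shapiro's lemma and the inductivity of local constants in degree zero. Over each $F'$ the lift is good, and it is automorphic by solvable descent. So we may assume that $V$ is automorphic.

By Proposition \ref{relative} and Lemma \ref{component}, the sign $(-1)^{h^1_f(F,V)}w(V)$ is the same for all good lifts on the same components above $p$. All of them are automorphic. Add to $S$ a place that splits in $F(\rhobar,\zeta_p)$, with the component of rank one monodromy from Remark \ref{monodromy}, and keep the other components. This gives a lift with the opposite value of $w$. So we may assume that $h^1_f(F,V)$ is even, and we must show that $w(V)=1$. Repeated use of Proposition \ref{lower} reduces us to $b(V)=0$, which is Proposition \ref{sign}.
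\end{proof}

We return to an arbitrary number field $K$ and to $T$ and $T_v^+$ as in the introduction. We say that $T$ satisfies \textit{Hypothesis $(\star)$} if
\begin{enumerate}
\item $p$ is unramified in $K$ and $p\geq4n[K:\Q]+2$,
\item $\Ind_K^\Q\Tbar$ is absolutely irreducible over $\Q(\zeta_p)$, and
\item for each $v\mid p$, $\Sym^2\Tbar{}_v^+$ has no quotient isomorphic to $\omega^2$.
\end{enumerate}

\begin{thm}\label{main}
If $T$ satisfies Hypothesis $(\star)$, then $(-1)^{r(V)}=w(V)$.
\end{thm}
\begin{proof}
Put $T_0=\Ind_K^\Q T$, with the Lagrangian $T_0^+=\bigoplus_{v\mid p}\Ind_{K_v}^{\Q_p}T_v^+$. Shapiro's lemma gives $r(V_0)=r(V)$. Let $\delta$ be the determinant of $\Ind_K^\Q1$. At a prime $l\neq p$, induction multiplies the local root number by $\delta_l(-1)^n$. As $\delta$ is unramified at $p$, the product of these factors is $\delta_\infty(-1)^n=(-1)^{nr_2}$, and the factor at $p$ is unchanged. So $w(V_0)=w(V)$.

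We next construct a local lift at $p$. By \cite[Theorem 6.4.4]{EG}, each $\Tbar{}_v^+$ has a crystalline, potentially diagonalizable lift $U_v$ whose weights at each embedding are as far apart as we like. Twist by crystalline characters with trivial reduction, so that all weights, for all $v$ and all embeddings, are at least $2$ and differ pairwise by at least $2$.

By condition (3) and duality, $H^2(K_v,(\Sym^2U_v)(-1))=0$. So the class of $\Tbar|_{G_{K_v}}$ lifts to a symplectic extension of $U_v^*(1)$ by $U_v$. It is crystalline, because $H^1=H^1_f$ for a crystalline representation with weights at least $2$. It is potentially diagonalizable by \cite[Section 1.4]{BLGGT}. The sum $T_1$ of the inductions of these extensions to $\Q_p$ satisfies (G1), and $T_1^+$ has the same reduction as $T_0^+$. Moreover $H^1_+(V_1)=H^1_f(\Q_p,V_1)$, since the first is contained in the second and both are Lagrangian.

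By Theorem \ref{lifting} and Remark \ref{monodromy}, $\Tbar_0$ has a good lift $V_2$ over $\Q$ that lies on a component through $V_1$ at $p$. As $H^0(\Q_p,V_1^-)=0$, Lemmas \ref{component} and \ref{greenberg} give
\[[\overline{H^1_+(V_0)}:\overline{H^1_f(\Q_p,V_2)}]=[\overline{H^1_+(V_0)}:\overline{H^1_+(V_1)}]\equiv h^0(\Q_p,V_0^-).\]
Propositions \ref{relative} and \ref{good} now give
\begin{align*}
(-1)^{r(V_0)}&=(-1)^{h^1_f(\Q,V_2)}\prod_{l\neq p}\varepsilon_l(V_0)\varepsilon_l(V_2)\\
&=(\det V_2^+)(-1)\prod_{l\neq p}\varepsilon_l(V_0).
\end{align*}
The crystalline characters $\det V_2^+$ and $\det V_1^+$ have the same weight, and $\det V_1^+$ is congruent to $\det V_0^+$. So all three take the same value at $-1$, and the right hand side is $w(V_0)$.
\end{proof}

We make the case of characters explicit. Let $L/K$ be a quadratic extension in which all places above $p$ split, and let $\Sigma$ contain one place of $L$ above each of them. Let $\psi:G_L\rightarrow\cO^*$ be a continuous character with $\det\Ind_L^K\psi=\cy$. Then $T=\Ind_L^K\psi$ is a symplectic lattice, with Lagrangians given by the restrictions of $\psi$ at $\Sigma$. Let $\Gamma^-$ be the largest quotient of $G_L$ that is a free $\Z_p$-module on which $\Gal(L/K)$ acts by $-1$.

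\begin{cor}\label{characters}
Suppose that $T$ satisfies Hypothesis $(\star)$ and that $w(V)=-1$. Then for every continuous character $\theta:\Gamma^-\rightarrow\Qbar_p^*$ with trivial reduction, there is a non-zero class in $H^1(L,\psi\theta)$ that is unramified outside $\Sigma$.
\end{cor}
\begin{proof}
Twisting by $\theta$ preserves the determinant and Hypothesis $(\star)$. It also preserves $w$. Indeed $\theta$ is trivial at the non-split places, and at a split place the local sign is a value of $\psi\theta$ at $-1$. Condition (3) implies $H^0(K_v,V_v^-)=0$ for all these twists. So their Selmer groups have odd dimension by Theorem \ref{main}.
\end{proof}

\begin{rem}
\begin{enumerate}
\item If $L$ has no CM subfield, every de Rham character of $G_L$ is a finite order character times an integral power of $\cy$. None of the characters $\psi\theta$ is then de Rham, so the corollary cannot be reached by deforming from a motive inside the family.
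\item Hypothesis $(\star)$ is needed for the lifting and automorphy theorems. We have not proved the formula without it; in particular small primes and residually reducible representations are not covered.
\end{enumerate}
\end{rem}

The proof gives no construction of the classes in Corollary \ref{characters}. For CM fields one expects them to come from algebraic cycles, and it would be interesting to know what replaces these cycles for other fields.

\begin{thebibliography}{99}
\bibitem{AB} J. Adams, D. Barbasch, \emph{Genuine representations of the metaplectic group}, Compositio Math. 113 (1998).
\bibitem{All} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem{Art} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61 (2013).
\bibitem{AG} H. Atobe, W. T. Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. 210 (2017).
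\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.
\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem{BC} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem{BCsign} J. Bella\"iche, G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem{BG} R. Bellovin, T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).
\bibitem{BD} M. Bertolini, H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).
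\bibitem{BKNO} A. Burungale, S. Kobayashi, K. Nakamura, K. Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv:2508.17776.
\bibitem{CM} F. Calegari, B. Mazur, \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu 8 (2009).
\bibitem{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{DD} T. Dokchitser, V. Dokchitser, \emph{On the Birch--Swinnerton-Dyer quotients modulo squares}, Ann. of Math. 172 (2010).
\bibitem{DM} V. Dokchitser, C. Maistret, \emph{On the parity conjecture for abelian surfaces}, Proc. Lond. Math. Soc. 127 (2023).
\bibitem{EG} M. Emerton, T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215 (2023).
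\bibitem{Fla} M. Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. 412 (1990).
\bibitem{GI} W. T. Gan, A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\Mp_{2n}$}, Ann. of Math. 188 (2018).
\bibitem{GQT} W. T. Gan, Y. Qiu, S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).
\bibitem{GJS} S. Garai, S. Jha, S. Shekhar, \emph{$p$-parity conjecture for Panchishkin Galois representations}, arXiv:2611.08316.
\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem{Ish} H. Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters}, Int. Math. Res. Not. (2024).
\bibitem{JN} C. Johansson, J. Newton, \emph{Parallel weight $2$ points on Hilbert modular eigenvarieties and the parity conjecture}, Forum Math. Sigma 7 (2019).
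\bibitem{KV} M. Kashiwara, M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).
\bibitem{KLR} C. Khare, M. Larsen, R. Ramakrishna, \emph{Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. 127 (2005).
\bibitem{Kis} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem{Liu} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem{Loe} D. Loeffler, \emph{Overconvergent algebraic automorphic forms}, Proc. Lond. Math. Soc. 102 (2011).
\bibitem{Lud} J. Ludwig, \emph{On endoscopic $p$-adic automorphic forms for $\SL_2$}, Doc. Math. 23 (2018).
\bibitem{MR} B. Mazur, K. Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. 166 (2007).
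\bibitem{Moe} C. M{\oe}glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014).
\bibitem{MT} C. M{\oe}glin, M. Tadi\'c, \emph{Construction of discrete series for classical $p$-adic groups}, J. Amer. Math. Soc. 15 (2002).
\bibitem{NekSC} J. Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem{Nek3} J. Nekov\'a\v{r}, \emph{On the parity of ranks of Selmer groups III}, Doc. Math. 12 (2007).
\bibitem{NekLC} J. Nekov\'a\v{r}, \emph{Compatibility of arithmetic and algebraic local constants (the case $\ell\neq p$)}, Compos. Math. 151 (2015).
\bibitem{PT} S. Patrikis, R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).
\bibitem{PX} J. Pottharst, L. Xiao, \emph{On the parity conjecture in finite-slope families}, arXiv:1410.5050.
\bibitem{Shi} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essent. Number Theory 3 (2024).
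\bibitem{SU} C. Skinner, E. Urban, \emph{Sur les d\'eformations $p$-adiques de certaines repr\'esentations automorphes}, J. Inst. Math. Jussieu 5 (2006).
\bibitem{Zha} W. Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. 2 (2014).
\end{thebibliography}

\end{document}
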